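\documentclass[12pt]{article}
\usepackage{amsmath,mathrsfs,amssymb,amsthm,times}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\def\dd#1{{\,\rm d}#1}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}

\title{An inverse theorem and asymptotic normality of Euclid's
algorithm on arbitrary independent inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Euclid's algorithm forgets the distribution of its two
inputs exponentially fast, provided only that they are independent and
not too concentrated. As a consequence, the number of divisions
satisfies central and local limit theorems for inputs drawn from
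arbitrary sets, down to a sharp density threshold, and in particular
for two random primes.
\end{abstract}

\section{Introduction}

Let $m>n\ge1$ be integers. Euclid's algorithm starts from $r_0=m$,
$r_1=n$ and performs the divisions $r_{j-1}=a_jr_j+r_{j+1}$ until
$r_{L+1}=0$. Denote by $L(m,n)$ the number $L$ of divisions. Since
\[
    \binom mn=h_{a_1}\cdots h_{a_L}\binom{\gcd(m,n)}{0},
    \qquad h_a:=\begin{pmatrix}a&1\\1&0\end{pmatrix},
\]
$L(m,n)$ counts the factors in an ordered factorization in a semigroup
of matrices. Put $L(n,m)=L(m,n)$ and $L(m,m)=1$.

Let $U$ and $V$ be \emph{independent} random variables with values in
$\{1,\dots,N\}$, $N\ge3$. Define $L_N:=L(U,V)$ and
\[
    \Delta:=N^2\max_{m,n}\PP(U=m,V=n),\qquad
    \Lambda:=\log(\Delta\log N).
\]
Nothing else is assumed about $U$ and $V$. If they are uniform on two
sets $\mathscr A$ and $\mathscr B$, then
$\Delta=N^2/(|\mathscr A||\mathscr B|)$. Let $\mu:=12\pi^{-2}\log2$,
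and let $\sigma^2\approx0.516$ be Hensley's constant, defined by
\eqref{stheta} below. All implied constants are absolute.

Our first theorem describes the distribution of $L_N$.

\begin{thm}\label{T1}
Uniformly for real $z$ and integer $k$,
\begin{align}
    \PP\left(\frac{L_N-\mu\log N}{\sigma\sqrt{\log N}}\le z\right)
    &=\frac1{\sqrt{2\pi}}\int_{-\infty}^ze^{-t^2/2}\dd t
    +O\left(\frac{\Lambda}{\sqrt{\log N}}\right),\label{clt}\\
    \PP(L_N=k)&=\frac{e^{-(k-\mu\log N)^2/(2\sigma^2\log N)}}
    {\sigma\sqrt{2\pi\log N}}
    +O\left(\frac{\Lambda}{\log N}\right).\label{llt}
\end{align}
The mean and the standard deviation of $L_N$ are $\mu\log N+O(\Lambda)$
and $\sigma\sqrt{\log N}+O(\Lambda)$. Moreover, there is an absolute
constant $c>0$ such that for all integers $b\ge1$ and $j$
\begin{equation}\label{modb}
    \PP(L_N\equiv j \bmod b)=\frac1b+O\bigl(\Delta N^{-c/b^2}\bigr).
\end{equation}
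\end{thm}

Thus both limit theorems hold whenever $\log\Delta=o(\sqrt{\log N})$.
This condition is sharp. If $U$ and $V$ are uniform on the multiples
of $d$, then $\Delta\asymp d^2$ and the distribution is shifted by
$\mu\log d$. Independence cannot be dropped either, since the pairs
with $L(m,n)>\mu\log N$ form a set of density about $1/2$.

\begin{cor}\label{C1}
If $U$ and $V$ are independent and uniform on the primes up to $N$, then
Theorem~\ref{T1} holds with $\Delta=O(\log^2N)$ and
$\Lambda=O(\log\log N)$.
\end{cor}

The reason behind Theorem~\ref{T1} is that the algorithm itself becomes
insensitive to the input. Let $X:=(\max(U,V),\min(U,V))/\gcd(U,V)$. For
an integer $Y\ge1$, define
\[
    \Sigma_Y:=\{(x,y): 1\le y\le Y<x,\ \gcd(x,y)=1\},\qquad
    \nu_Y(x,y):=\frac{2}{x(x+y)}.
\]
We shall see that $\nu_Y$ is a probability distribution on $\Sigma_Y$.
If the first coordinate of $X$ exceeds $Y$, then exactly one pair of
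consecutive remainders of $X$ lies in $\Sigma_Y$; call it $Z_Y$.
Otherwise put $Z_Y:=(0,0)$.

\begin{thm}\label{T2}
There is an absolute constant $\delta>0$ such that, for $1\le Y\le N$,
the total variation distance between the distribution of $Z_Y$ and
$\nu_Y$ is $O(\Delta(Y/N)^\delta)$.
\end{thm}

So after $O(\log(\Delta/\varepsilon))$ divisions the \emph{entire}
remaining execution is, up to probability $\varepsilon$, distributed
as for uniform inputs. This is nontrivial even when $\Delta$ is a small
power of $N$.

The average of $L$ was determined by Heilbronn \cite{Hei} and Dixon
\cite{Dix}. Vall\'ee \cite{Val} treated the averages of general costs by
transfer operators and Delange's Tauberian theorem. For uniform inputs,
Hensley \cite{Hen} proved the central and local limit theorems, and
Baladi and Vall\'ee \cite{BV} obtained optimal rates for a large class
of costs. Hwang and Janson \cite{HJ} derived asymptotic normality for
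ordered factorizations of integers from Delange's theorem alone, and
suggested that their method should apply to Euclidean algorithms; this
was carried out by Morris \cite{Mor}. Congruence data to a fixed modulus
were incorporated by Lee and Sun \cite{LS}. Very recently, Kim and Lee
\cite{KL} proved the central limit theorem for a fixed denominator and a
uniform numerator.

These results all need inputs with a regular structure. For irregular
sets one can multiply a large deviation bound by $\Delta$. This yields
laws of large numbers, as in the work of David, Kim, Mor and Shapira
\cite{DKMS} on prime numerators, but says nothing on the scale
$\sqrt{\log N}$. We know of no earlier limit law for prime inputs.
Corollary~\ref{C1} may be compared with the local limit theorem of
Drmota, Mauduit and Rivat \cite{DMR} for the sum of digits of primes.

With arbitrary weights on the inputs there is no Dirichlet series to
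analyze. We therefore first remove the weights, by an elementary
argument. Let $\cC_Y:=\{(x,y)\in\ZZ^2:x>y>0,\ x>Y\}$. Call a function
$K$ on $\ZZ^2$ \emph{$(\theta,Y)$-invariant} if $|K|\le1$, $K$ vanishes
outside $\cC_Y$, and
\[
    K(h_av)=e^{i\theta}K(v)\qquad(a\ge1,\ v\in\cC_Y).
\]
The examples to keep in mind are $e^{i\theta L}$ and, with $\theta=0$,
any bounded function of the remainders after they have crossed $Y$. The
following inverse theorem says that if such a function correlates with
a product, then it is biased on an arithmetic progression.

\begin{prop}\label{P1}
There is an absolute constant $C$ with the following property. Let
$0<\eta\le1/2$ and $N/Y\ge\eta^{-C}$, and let $K$ be
$(\theta,Y)$-invariant. Suppose that
\[
    \Bigl|\sum_{m,n\le N}\alpha(m)\beta(n)K(m,n)\Bigr|\ge\eta N^2
\]
for some $\alpha,\beta$ with $|\alpha|,|\beta|\le1$. Then there are a
modulus $r\le\eta^{-C}$, a vector $w_0\in\ZZ^2$ and a rectangle
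$D\subseteq[1,N]^2$ such that
\[
    \Bigl|\sum_{w\in D,\ w\equiv w_0\bmod r}K(w)\Bigr|\ge\eta^CN^2.
\]
\end{prop}

We split off the first few divisions and apply the Cauchy--Schwarz
inequality, as Bourgain and Kontorovich \cite{BK} do in their work on
Zaremba's conjecture. With two weights this leaves four linear forms in
two variables, so quadratic phases are a possible obstruction. We
exclude them by the degree-lowering method of Peluse \cite{Pel} and
Peluse--Prendiville \cite{PP}, together with Gowers's argument on
additive quadruples \cite{Gow}. The new point is that, for an invariant
function, the shift and the frequency in that argument are the two rows
of a unimodular matrix, and an additive relation between second rows
rarely holds for the first rows as well.

The sums over progressions are then estimated by transfer operators.
Here we combine Dolgopyat's method \cite{Dol}, in the form given in
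\cite{BV}, with the large dimension of representations of
$\SL_2(\ZZ/r\ZZ)$, in the spirit of \cite{BGS,MOW}. We give the details
because we need unbounded quotients and uniformity in $r$ at the same
time.

\section{Invariant functions, transfer operators, and proofs}

\paragraph{Words.} A \emph{word} of length $|\gamma|=k$ is a product
\[
    \gamma=h_{a_1}\cdots h_{a_k}
    =\begin{pmatrix}q&q'\\p&p'\end{pmatrix}.
\]
Here $p/q=[0;a_1,\dots,a_k]$, $p'/q'$ is the preceding convergent,
$\det\gamma=(-1)^k$, and all entries lie in $[0,q]$. Different words
give different matrices, and $O(R^2)$ words have $q\le R$. If $v=(x,y)$
with $x>y>0$, then $k$ divisions take $\gamma v$ to $v$.

We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to
$\ZZ$. The letters $C,c,\delta$ denote positive absolute constants, not
always the same. Until the end of the proof of Proposition~\ref{P1}, $K$
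is $(\theta,Y)$-invariant, $K_N$ is its restriction to $[1,N]^2$
(extended by zero), $0<\eta\le1/2$, and $N/Y\ge\eta^{-C}$ with $C$
large. Both $A\lesssim B$ and $B\gtrsim A$ mean $A\le\eta^{-C}B$.

\paragraph{Linear equations in the entries.} The only arithmetic needed
for Proposition~\ref{P1} is the following.

\begin{lem}\label{L1}
Let $c_1,\dots,c_5$ be integers of size $O(R^2)$, with $c_1,\dots,c_4$
not all zero. Then $O(R^{3/2})$ integer matrices of determinant $\pm1$
with entries $q,q',p,p'\in[-R,R]$ satisfy $c_1q+c_2q'+c_3p+c_4p'=c_5$.
\end{lem}

\begin{proof}
Permuting rows and columns, assume $c_4\ne0$. Eliminating $p'$ from
$qp'-q'p=\pm1$ gives
\[
    (c_4q'+c_3q)(c_4p+c_2q)=(c_2c_3-c_1c_4)q^2+c_4c_5q\mp c_4^2.
\]
The right-hand side vanishes for at most two values of $q$, and each of
these allows $O(R)$ pairs $(q',p)$. Every other $q$ allows $O(R^{1/2})$
pairs, by the divisor bound.
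\end{proof}

\paragraph{Splitting off the first divisions.} Let $T\ge2$ and
$1/\varepsilon\ge2$ be integers, let $R:=T/\varepsilon$, and assume
$N/Y\ge R^6$. Let $\cG$ be the set of words with $q'\le T<q\le R$, and
$B:=[1,N/T]^2\cap\ZZ^2$. We claim that if $|\Phi|\le1$ and $\Phi$ is
supported in $[1,N]^2$, then
\begin{equation}\label{split}
    \sum_w\Phi(w)K(w)=\sum_{\gamma\in\cG}e^{i\theta|\gamma|}
    \sum_{v\in B}\Phi(\gamma v)K(v)+O(\varepsilon N^2).
\end{equation}
Indeed, $w=(m,n)\in\cC_Y\cap[1,N]^2$ has at most one representation
$w=\gamma v$ with $\gamma\in\cG$ and $v=(x,y)$, $x>y>0$. It has one
unless $n/m$ has reduced denominator at most $R$, or
$|n/m-p'/q'|\le1/(q'R)$ for some $q'\le T$. For each $m$ this excludes
$O(R^2+\varepsilon m)$ values of $n$. In a representation,
$m/(2R)\le x\le N/T$, so $v\in B\cap\cC_Y$ unless $m\le2RY$. This proves
\eqref{split}. In the next two lemmas we take $\varepsilon\asymp\eta$ so
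small that all errors $O(\varepsilon N^2)$ add up to at most
$\eta N^2/2$, and $T=\lceil\eta^{-C}\rceil$ with $C$ large.

\begin{lem}\label{L2}
If $\Phi$ is as above and $|\sum_w\Phi(w)K(w)|\ge\eta N^2$, then there
are a square $B\subseteq[1,N]^2$ and words $\gamma,\tilde\gamma$ with
entries $\lesssim1$ such that their four rows are pairwise
non-proportional, $\det(\gamma-\tilde\gamma)\ne0$, and
\[
    \Bigl|\sum_{v\in B}\Phi(\gamma v)
    \overline{\Phi(\tilde\gamma v)}\Bigr|\gtrsim N^2.
\]
\end{lem}

\begin{proof}
By \eqref{split} and the Cauchy--Schwarz inequality in $v$,
\[
    \sum_{\gamma,\tilde\gamma\in\cG}\Bigl|\sum_{v\in B}
    \Phi(\gamma v)\overline{\Phi(\tilde\gamma v)}\Bigr|
    \ge\tfrac14\eta^2N^2T^2.
\]
Given $\gamma$ and $\det\tilde\gamma$, each forbidden relation is a
nontrivial linear equation in the entries of $\tilde\gamma$. By
Lemma~\ref{L1}, the forbidden pairs contribute
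$O(R^{7/2}N^2/T^2)=O(\varepsilon^{-7/2}T^{3/2}N^2)$, which is less than
half of the lower bound. There are $\lesssim1$ other pairs.
\end{proof}

\paragraph{Frequencies of differences.} The next lemma is the key step.
Let $e_1,e_2$ be the standard basis of $\ZZ^2$ and write $w=(w_1,w_2)$.

\begin{lem}\label{L3}
Let $j\in\{1,2\}$, and let $h$ be an integer with $|h|\le\eta^CN$, where
$C$ is large. If
\[
    \Bigl|\sum_wK_N(w+he_j)\overline{K_N(w)}\,e(\xi w_j)\Bigr|
    \ge\eta N^2,
\]
then $\|r\xi\|\lesssim1/N$ for some positive integer $r\lesssim1$.
\end{lem}

\begin{proof}
We may assume $|h|\le N/R^6$. Let $\ell_\gamma$ be the $j$-th row of
$\gamma$ and $z_\gamma:=\gamma^{-1}e_j$. Up to the sign $\det\gamma$ and
a fixed rotation by a right angle, $z_\gamma$ is the \emph{other} row of
$\gamma$.

Replace $K_N(w+he_j)$ by $K(w+he_j)$, at a cost $O(|h|N)$, and apply
\eqref{split}. For $v\in B\cap\cC_Y$ we have
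\[
    K(\gamma v+he_j)=e^{i\theta|\gamma|}K(v+hz_\gamma)
\]
unless $v+hz_\gamma\notin\cC_Y$, which happens for $O(|h|RN)$ points
$v$. The condition $\gamma v\in[1,N]^2$ reads $qx+q'y\le N$. Cut $B$ into
squares of side $S:=\lfloor N/R^4\rfloor$. For each $\gamma$, discard the
$O(SN)$ points in squares that are incomplete or meet the line
$qx+q'y=N$. Summed over $\gamma$, all these errors are
$O(\varepsilon N^2)$.

There are at most $N^2/(TS)^2$ squares. Hence there are a square $B'$, a
set $\cG'\subseteq\cG$ of words with the same determinant, and numbers
$c_\gamma$ of modulus one such that
\[
    \sum_{\gamma\in\cG'}c_\gamma\,\EE_{v\in B'}\,
    K(v+hz_\gamma)\overline{K(v)}\,e(\xi\ell_\gamma v)
    \ge\tfrac14\eta T^2\gg\eta^3R^2,
\]
where $\EE_{v\in B'}$ denotes the average. Replacing $v$ by $v+hu$ with
$u\in[1,R]^2$ changes each average by $O(|h|R/S)=O(1/R)$. Summing over
$u$, we obtain
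\[
    \Bigl|\EE_{v\in B'}\sum_{u,u'}\overline{K(v+hu)}\,K(v+hu')\,
    G_v(u,u')\Bigr|\gg\eta^3R^4,
\]
where $u\in[1,R]^2$, $u'\in[-R,2R]^2$, and
\[
    G_v(u,u'):=\sum_{\gamma\in\cG':\ z_\gamma=u'-u}c_\gamma\,
    e\bigl(\xi\ell_\gamma(v+hu)\bigr).
\]
Thus the operator norm of the matrix $G_v$ is $\gg\eta^3R^2$ on average,
and so $\EE_v\operatorname{tr}\bigl((G_vG_v^*)^2\bigr)\gg\eta^{12}R^8$.
Expanding the trace gives quadruples $\gamma_1,\dots,\gamma_4\in\cG'$
with $z_{\gamma_1}-z_{\gamma_2}+z_{\gamma_3}-z_{\gamma_4}=0$, each with
at most $R^2$ choices of the matrix indices. Consequently
\begin{equation}\label{quad}
    \sum\bigl|\EE_{v\in B'}\,e(\xi\ell v)\bigr|\gg\eta^{12}R^6,\qquad
    \ell:=\ell_{\gamma_1}-\ell_{\gamma_2}+\ell_{\gamma_3}-\ell_{\gamma_4},
\end{equation}
the sum being over these quadruples.

If $\ell=0$, the relation holds for both rows, so that
$\gamma_4=\gamma_3+M$ with $M=\gamma_1-\gamma_2$. For $M\ne0$, the
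equation $\det(\gamma_3+M)=\det\gamma_3$ is a nontrivial linear equation
in the entries of $\gamma_3$. By Lemma~\ref{L1}, only $O(R^{11/2})$
quadruples have $\ell=0$, which is negligible in \eqref{quad}. Hence
$|\EE_{v\in B'}e(\xi\ell v)|\gtrsim1$ for some $\ell\ne0$. Let $r$ be the
absolute value of a nonzero entry of $\ell$. Summing the geometric
series gives $\|r\xi\|\lesssim1/S\lesssim1/N$.
\end{proof}

\paragraph{Proof of Proposition~\ref{P1}.} We first show that $\alpha$
can be replaced by a linear phase. Let
\[
    F(m):=\frac1N\sum_n\beta(n)K_N(m,n),\qquad
    M(h):=\max_\xi\Bigl|\sum_mF(m+h)\overline{F(m)}\,e(\xi m)\Bigr|.
\]
Then $|F|\le1$ and $\sum|F(m)|^2\ge\eta^2N$. Lemma~\ref{L2}, applied to
$\Phi(m,n)=\overline{F(m)}\beta(n)$ on $[1,N]^2$, gives
\[
    \Bigl|\sum_{v\in B}F(\ell_1v)f_2(\ell_2v)f_3(\ell_3v)
    f_4(\ell_4v)\Bigr|\gtrsim N^2,
\]
where $|f_i|\le1$ and the $\ell_i$ are pairwise non-proportional forms
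with coefficients $\lesssim1$.

Choose an integer $d\ne0$ and vectors $u_2,u_3,u_4\in\ZZ^2$, all of size
$\lesssim1$, with $\ell_iu_i=0$ and $\ell_1u_i=d$. Translate $v$ by
$\sum k_iu_i$, where $1\le k_i\le H:=\lfloor\eta^CN\rfloor$. If $C$ is
large, this changes the sum by less than half its size. Averaging over
the $k_i$ and fixing a suitable $v$, we get
\[
    \Bigl|\sum_{k_2,k_3,k_4}F\bigl(m_0+d(k_2+k_3+k_4)\bigr)\,
    g_2g_3g_4\Bigr|\gtrsim N^3,
\]
where $|g_i|\le1$ and $g_i$ does not depend on $k_i$. Apply the
Cauchy--Schwarz inequality in $(k_2,k_3)$, which removes $g_4$ and
duplicates $k_4$. For fixed $k_4,k_4'$, the resulting sum over $k_2,k_3$
is at most $H\,M(d(k_4-k_4'))$, by Fourier inversion and Parseval's
identity. Hence $\sum_hM(h)\gtrsim N^2$. So for some $\eta_1\gtrsim1$
there are at least $\eta_1N$ integers $h\in[-N,N]$ with
$M(h)\ge\eta_1N$. Let $\xi_h$ be a frequency attaining $M(h)$.

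Let $\mathscr H$ be a set of $\gtrsim N$ of these integers whose
diameter is small enough for Lemma~\ref{L3} to apply with $\eta_1^2/2$
in place of $\eta$. In $\sum_{h\in\mathscr H}M(h)$, insert the
definition of $F(m+h)$ and apply the Cauchy--Schwarz inequality in
$(m,n)$. This gives
\[
    \sum_{h,h'\in\mathscr H}\Bigl|\sum_wK_N\bigl(w+(h-h')e_1\bigr)
    \overline{K_N(w)}\,e\bigl((\xi_h-\xi_{h'})w_1\bigr)\Bigr|
    \ge\eta_1^2N^2|\mathscr H|^2.
\]
Thus for some $h'$ and $\gtrsim N$ values of $h$, the inner sum is at
least $\eta_1^2N^2/2$ in modulus. By Lemma~\ref{L3}, $\xi_h-\xi_{h'}$
then lies at distance $\lesssim1/N$ from a fraction with denominator
$\lesssim1$. By the pigeonhole principle, there is a single $\xi_0$ with
$\|\xi_h-\xi_0\|\le\eta_1/(20N)$ for $\gtrsim N$ values of $h$. Writing
$\hat F(t)=\sum F(m)e(tm)$, we obtain
\[
    N^3\lesssim\sum_h\Bigl|\sum_mF(m+h)\overline{F(m)}e(\xi_0m)\Bigr|^2
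    =\int_0^1|\hat F(t)|^2|\hat F(t+\xi_0)|^2\dd t\le N\max|\hat F|^2.
\]
Therefore $|\sum e(\xi_1m)\beta(n)K_N(m,n)|\gtrsim N^2$ for some $\xi_1$.

Repeat the argument with the two coordinates interchanged, using
Lemma~\ref{L3} with $j=2$. We get $\xi\in\mathbb R^2$ such that
\begin{equation}\label{lin}
    \Bigl|\sum_we(\xi\cdot w)K_N(w)\Bigr|\gtrsim N^2.
\end{equation}
Now Lemma~\ref{L2} shows that the sum of
$e(\xi\cdot(\gamma-\tilde\gamma)v)$ over the lattice points of a convex
subset of $[1,N]^2$ is $\gtrsim N^2$ in modulus. Hence both coordinates
of $(\gamma-\tilde\gamma)^{\mathsf T}\xi$ are at distance $\lesssim1/N$
from integers. The same then holds for $r\xi$, where
$r:=|\det(\gamma-\tilde\gamma)|\lesssim1$ is nonzero. So $[1,N]^2$ can be
cut into $\lesssim1$ sets, each a rectangle intersected with a residue
class modulo $r$, on which $e(\xi\cdot w)$ is constant up to an error
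$\eta^C$ with $C$ as large as we wish. The proposition follows from
\eqref{lin}. \qed

\paragraph{Transfer operators.} Let $\Omega_r$ be the set of vectors
$\omega\in(\ZZ/r\ZZ)^2$ whose coordinates generate $\ZZ/r\ZZ$. For
functions $f(u,\omega)$ that are $C^1$ in $u\in[0,1]$, define
\[
    \cL_sf(u,\omega):=\sum_{a\ge1}(a+u)^{-2s}
    f\left(\frac1{a+u},h_a\omega\right)\qquad(t:=\Im s).
\]
With $\gamma u:=(p+p'u)/(q+q'u)$, the iterates are
\[
    \cL_s^kf(u,\omega)=\sum_{|\gamma|=k}(q+q'u)^{-2s}
    f(\gamma u,\gamma\omega).
\]
For words of length $k$ we have $q^{-2}=O(2^{-k})$, $\sum q^{-2}=O(1)$,
and $\sum q^{-3/2}\le(\sum_aa^{-3/2})^k\le2.7^k$.

On functions independent of $\omega$, $\cL_s$ is the classical operator
of the Gauss map. We recall the following facts from
\cite[Proposition~0 and Theorem~3]{BV}. There are $0<\varepsilon_0<1/4$
and $\rho<1$ such that, for $|s-1|\le\varepsilon_0$,
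\begin{equation}\label{pert}
    \cL_s^k=\lambda(s)^k\Pi_s+O(\rho^k)\qquad\text{on }C^1[0,1].
\end{equation}
Here $\Pi_s$ is a projection onto the multiples of an eigenfunction
$\psi_s$, and $\lambda,\Pi,\psi$ are analytic in $s$. At $s=1$ we have
$\lambda(1)=1$, $\psi_1(u)=1/(1+u)$, and $\Pi_1f$ is proportional to
$\int_0^1f$. Moreover $\lambda'(1)<0<(\log\lambda)''(1)$. Decreasing
$\varepsilon_0$, we may assume that $\lambda$ is injective on the disc
and that $|\lambda(s)|<1$ there when $\Re s\ge1$, $s\ne1$. For small
$\theta$, the root $s(\theta)$ of $e^{i\theta}\lambda(s)=1$ satisfies
\begin{equation}\label{stheta}
    2s(\theta)-2=i\mu\theta-\tfrac12\sigma^2\theta^2+O(|\theta|^3),
    \qquad\sigma^2>0.
\end{equation}

We also need two facts on $G_r:=\SL_2(\ZZ/r\ZZ)$. First, for an absolute
$\kappa>0$, the number of matrices in $\SL_2(\ZZ)$ with entries in
$[-R,R]$ and with a given image in $G_r$ is
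\begin{equation}\label{count}
    O\bigl(R^2/|G_r|+R^{2-\kappa}\bigr);
\end{equation}
see \cite[Theorem~3.2]{NS}. Second, an irreducible representation of
$G_r$ that does not factor through a smaller modulus has dimension
$\gg r^{1/2}$. For prime powers the dimension is at least a constant
times $r$ (see \cite[Lemma~7.1]{BG}), and the general case follows by
taking tensor products.

\paragraph{Uniform contraction.} Away from the eigenvalue in
\eqref{pert}, the iterates decay at a rate independent of $r$ and $t$.

\begin{lem}\label{L4}
There are $0<\delta_0\le\varepsilon_0/4$ and $\rho<1$ such that, for
$|\Re s-1|\le\delta_0$,
\begin{equation}\label{contr}
    \|\cL_s^kf\|_{C^1}\ll\bigl(r(2+|t|)\bigr)^C\rho^k\|f\|_{C^1}
\end{equation}
whenever $f$ has mean zero in $\omega$, or $f$ is independent of $\omega$
and $|t|\ge\varepsilon_0/2$.
\end{lem}

\begin{proof}
Assume first that $\Re s=1$; in the second case we allow
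$|t|\ge\varepsilon_0/4$. It suffices to treat even $k$, so that the words
lie in $\SL_2(\ZZ)$. At the cost of a factor $r^C$, we may regard $f$ as
a function of $u$ with values in one irreducible subspace $W$ of
$\ell^2(\Omega_r)$, on which $\gamma$ acts by the unitary map
$\gamma^*:\phi\mapsto\phi\circ\gamma$. Let $r_0$ be the least modulus
through which this action factors, and put
\[
    Q:=2+|t|+r_0,\qquad\|f\|_Q:=\sup|f|+Q^{-1}\sup|f'|.
\]
Termwise differentiation gives
\begin{equation}\label{LY}
    \sup|\cL_s^kf|\ll\sup|f|,\qquad
    \sup|(\cL_s^kf)'|\ll Q\sup|f|+2^{-k}\sup|f'|.
\end{equation}
Let $\|f\|_Q\le1$, and let $n$ be an even integer near $C\log Q$, with
$C$ large. We claim that
\begin{equation}\label{gain}
    \sup|\cL_s^{2n}f|\ll Q^{-1/4}.
\end{equation}

Suppose that $|t|\ge r_0$. Expand $\int_0^1|\cL_s^nf|^2$ as a sum over
pairs of words $\gamma,\tilde\gamma$, and put $y=q'/q$,
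$\tilde y=\tilde q'/\tilde q$. The phase of the corresponding term has
derivative $-2t(y-\tilde y)/((1+yu)(1+\tilde yu))$. Its amplitude is
$O(q^{-2}\tilde q^{-2})$ in $C^1$, since $Q2^{-n}\le1$. By partial
integration, the pairs with $|y-\tilde y|\ge Q^{-1/2}$ contribute
$O(Q^{-1/2})$. The number $\tilde y$ is an endpoint of the fundamental
interval of the reversed word. These intervals do not overlap and have
lengths $\asymp\tilde q^{-2}\ll1/Q$, so the other pairs also contribute
$O(Q^{-1/2})$. With $g:=\cL_s^nf$, the Cauchy--Schwarz inequality,
\eqref{pert} and \eqref{LY} now give
\[
    |\cL_s^ng|^2\ll\cL_1^n(|g|^2)\ll\int_0^1|g|^2+\rho^nQ\ll Q^{-1/2}.
\]

Suppose that $r_0>|t|$. Write each word of length $2n$ as
$\gamma_1\gamma_2$ with $|\gamma_1|=|\gamma_2|=n$. Then
\[
    \cL_s^{2n}f(u)=\sum_{\gamma_1}\sum_{\gamma_2}A(\gamma_1,\gamma_2,u)\,
    \gamma_2^*\gamma_1^*f(\gamma_10)+O(Q2^{-n}),
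\]
with $A\ll q_1^{-2}q_2^{-2}$, where $q_i$ is the entry $q$ of $\gamma_i$.
The terms with $q_2>30^n$ contribute $O(2^{-n})$. For the others,
\eqref{count} and a dyadic decomposition show that the sum of $q_2^{-2}$
over the $\gamma_2$ with a given image in $G_{r_0}$ is $O(n/|G_{r_0}|)$.
By Schur's orthogonality relations, the mean of
$|\langle g^*\phi_1,\phi_2\rangle|$ over $g\in G_{r_0}$ is at most
$(\dim W)^{-1/2}$ for unit vectors $\phi_1,\phi_2$. Hence
$\cL_s^{2n}f(u)\ll nr_0^{-1/4}+Q2^{-n}$. The dimension bound quoted above
in fact holds with any exponent less than $1$, by the same argument, and
the exponent $2/3$ gives $O(nr_0^{-1/3}+Q2^{-n})$. This proves
\eqref{gain}.

By \eqref{LY} and \eqref{gain}, $\cL_s^{3n}$ has norm $O(Q^{-1/4})$ for
$\|\cdot\|_Q$. Iteration gives \eqref{contr} when $Q$ exceeds an absolute
constant.

For bounded $Q$ there are finitely many representations $W$, up to
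isomorphism, and $t$ lies in a compact set. It is therefore enough to
show that the spectral radius of $\cL_s^2$ is less than $1$, unless $t=0$
and $W$ consists of constants. Otherwise, by \eqref{LY} and Hennion's
theorem \cite{Henn}, $\cL_s^2f=\lambda f$ for some $f\ne0$ and
$|\lambda|=1$. Then $|f|\le\cL_1^2|f|$, with equality because both sides
have the same integral. So $g(u):=(1+u)f(u)$ has constant norm, and
equality in the triangle inequality yields
\[
    (ab+1+bu)^{-2it}\,\gamma^*g(\gamma u)=\lambda g(u)
    \qquad(\gamma=h_bh_a;\ a,b\ge1).
\]
Let $a\to\infty$ in a residue class modulo $r_0$. Since $\gamma u\to1/b$,
we find that $t=0$ and that $g$ does not depend on $u$. Thus $g$ is an
eigenvector of all the $h_bh_a$, which generate $\SL_2(\ZZ)$. This group
is transitive on $\Omega_r$, so $g$ vanishes nowhere on $\Omega_r$. It is
also generated by unipotent matrices, each of which fixes a point of
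$\Omega_r$. Hence all the eigenvalues are $1$, and $g$ is constant on
$\Omega_r$.

Finally, on the disc with center $1+it$ and radius $\varepsilon_0/4$, the
operator $\cL_s^k$ is analytic and has norm $O((2+|t|)2.7^k)$. We have
proved \eqref{contr} on the vertical diameter. The two-constants theorem
extends it, with a larger $\rho<1$, to $|\Re s-1|\le\delta_0$.
\end{proof}

\paragraph{Sums over progressions.} Fix $\theta_0>0$ so small that, for
$|\theta|\le\theta_0$, we have $|s(\theta)-1|\le\delta_0/2$ and
$\Re(2s(\theta)-2)\le-\sigma^2\theta^2/4$. For such $\theta$ define
\[
    P_\theta(x,y):=x^{-2s(\theta)}\psi_{s(\theta)}(y/x).
\]
Call a $(\theta,Y)$-invariant function $K$ \emph{balanced} if it is
supported on coprime pairs and either $\theta_0<|\theta|\le\pi$, or
\[
    |\theta|\le\theta_0\quad\text{and}\quad
    \sum_{v\in\Sigma_Y}K(v)P_\theta(v)=0.
\]

\begin{lem}\label{L5}
If $K$ is balanced and $Y\le N$, then for every rectangle
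$D\subseteq[1,N]^2$ and every class $w_0$ modulo $r$,
\[
    \sum_{w\in D,\ w\equiv w_0\bmod r}K(w)\ll r^CN^2(Y/N)^\delta.
\]
\end{lem}

\begin{proof}
We may assume $w_0\in\Omega_r$. Let $1/N\le\tau\le1$. At a cost
$O(\tau N^2)$, replace the indicator of $D$ by $g(w/N)$, where $g$ is
smooth, vanishes unless its first argument lies in $[\tau,2]$, and has
$j$-th derivatives $O_j(\tau^{-j})$. Put
\[
    f_s(u,\omega):=2\cdot\mathbf 1_{\omega=w_0}
    \int_0^\infty g(z,zu)z^{2s-1}\dd z.
\]
This is entire in $s$, and
$\|f_s\|_{C^1}\ll_j\tau^{-j-1}(1+|t|)^{-j}$ for $|\Re s-1|\le\delta_0$.
Every coprime pair in $\cC_Y$ is uniquely $\gamma v$ with
$v\in\Sigma_Y$ and $|\gamma|\ge0$. By invariance and Mellin inversion,
the smoothed sum equals
\[
    \sum_{v=(x,y)\in\Sigma_Y}\frac{K(v)}{2\pi i}\int_{\Re s=1+\delta_0}
    \left(\frac Nx\right)^{2s}
    \sum_{k\ge0}e^{ik\theta}\cL_s^kf_s(y/x,v)\dd s.
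\]
Split $f_s$ into its mean over $\omega$ and the remainder. By
Lemma~\ref{L4} and \eqref{pert}, the series over $k$ continues to
$|\Re s-1|\le\delta_0$. Its only possible singularity comes from the term
$(1-e^{i\theta}\lambda(s))^{-1}\Pi_s$, applied to the mean, in the range
$|t|\le\varepsilon_0/2$.

If $|\theta|\le\theta_0$, move the line to $\Re s=1-\delta_0$. The residue
at $s(\theta)$ is $P_\theta(v)$ times a factor independent of $v$, so its
total contribution vanishes. If $\theta_0<|\theta|\le\pi$, then by
compactness $|1-e^{i\theta}\lambda(s)|\gg1$ for $\Re s\ge1-\delta_1$,
with a fixed $0<\delta_1\le\delta_0$, and we move to that line. In
either case the new line is $\Re s=1-\delta'$ for a fixed $\delta'>0$,
and the sum is
\[
    \ll(r/\tau)^C\sum_{y\le Y<x}(N/x)^{2-2\delta'}
    \ll(r/\tau)^CN^2(Y/N)^{2\delta'}.
\]
Take for $\tau$ a small power of $Y/N$.
\end{proof}

\paragraph{From progressions to independent inputs.} Let $K$ be balanced.
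Comparing Proposition~\ref{P1} with Lemma~\ref{L5}, we obtain, for a
smaller $\delta<1/2$ and all $|\alpha|,|\beta|\le1$,
\[
    \sum_{m,n\le N}\alpha(m)\beta(n)K(m,n)\ll N^2(Y/N)^\delta.
\]
(The sum vanishes if $N\le Y$.) Since $K$ is supported on coprime pairs
with $m>n$,
\[
    \EE K(X)=\sum_{d\ge1}\sum_{m,n\le N/d}
    \bigl(\PP(U=dm)\PP(V=dn)+\PP(V=dm)\PP(U=dn)\bigr)K(m,n).
\]
The term with index $d$ is $O(\Delta d^{-2}(dY/N)^\delta)$. Hence
\begin{equation}\label{main}
    \EE K(X)\ll\Delta(Y/N)^\delta\qquad(K\text{ balanced}).
\end{equation}
We also note that
\begin{equation}\label{small}
    \PP(X\notin\cC_Y)\ll\frac{\Delta}{N^2}\sum_{d\ge1}\min(Y,N/d)^2
    \ll\frac{\Delta Y}N.
\end{equation}

\paragraph{Proof of Theorem~\ref{T2}.} The eigenvalue equation says that
$P_\theta(v)=e^{i\theta}\sum_aP_\theta(h_av)$. We pass from
$\Sigma_{Y-1}$ to $\Sigma_Y$ by replacing each $v$ with first coordinate
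$Y$ by all the $h_av$. It follows that
\begin{equation}\label{Atheta}
    A(\theta):=\sum_{v\in\Sigma_Y}e^{i\theta L(v)}P_\theta(v)
    =e^{i\theta}\sum_{a\ge2}P_\theta(a,1)
\end{equation}
does not depend on $Y$. In particular,
$A(0)=\sum_{a\ge2}1/(a(a+1))=1/2$, so $\nu_Y=2P_0$ is a probability
distribution on $\Sigma_Y$.

Let $E\subseteq\Sigma_Y$. For a coprime pair $w\in\cC_Y$, let
$K(w)=1-\nu_Y(E)$ if the algorithm started at $w$ passes through $E$,
and $K(w)=-\nu_Y(E)$ if not. Let $K=0$ elsewhere. This function is
$(0,Y)$-invariant and balanced. By \eqref{main} and \eqref{small},
$\PP(Z_Y\in E)=\nu_Y(E)+O(\Delta(Y/N)^\delta)$, uniformly in $E$. \qed

\paragraph{Proof of \eqref{clt}.} For a coprime pair $w\in\cC_Y$, let
$J(w)$ be the number of divisions needed to reach $\Sigma_Y$. Since
$r_{j+2}<r_j/2$, we have $J(X)\ll\log(2N/Y)$. Choose
\begin{equation}\label{Y}
    Y:=\bigl\lfloor N(\Delta\log^2N)^{-1/\delta}\bigr\rfloor.
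\end{equation}
If $Y<\sqrt N$, then $\Lambda\gg\log N$, and \eqref{clt}, \eqref{llt} and
the moment estimates are trivial because $L_N=O(\log N)$. So assume
$Y\ge\sqrt N$.

Theorem~\ref{T2} applies both to $(U,V)$ and to a uniform pair
$(U',V')$. We can therefore couple them so that they have the same
$Z_Y\in\Sigma_Y$, except with probability $O(\log^{-2}N)$. When they do,
$L_N':=L(U',V')$ differs from $L_N$ by $O(\Lambda)$. In particular
$\EE(L_N-L_N')^2\ll\Lambda^2$. By \cite[Theorem~3]{BV}, $L_N'$ satisfies
\eqref{clt} with error $O(1/\sqrt{\log N})$, and has mean
$\mu\log N+O(1)$ and variance $\sigma^2\log N+O(1)$. This proves
\eqref{clt} and the estimates for the mean and the standard deviation.

\paragraph{The characteristic function.} Let
$\chi(\theta):=\EE e^{i\theta L_N}$. For $\theta_0<|\theta|\le\pi$, the
restriction of $e^{i\theta L}$ to the coprime pairs in $\cC_1$ is
balanced, so
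\begin{equation}\label{far}
    \chi(\theta)\ll\Delta N^{-\delta}.
\end{equation}
Now let $|\theta|\le\theta_0$ and $s=s(\theta)$, and let $Y\le N$ be
large. For real $z\ge1$, comparison with an integral gives
\[
    \sum_{1\le y\le z<x}P_\theta(x,y)
    =z^{2-2s}\bigl(I(\theta)+O(1/z)\bigr),\qquad
    I(\theta):=\int_1^\infty\!\!\int_0^1P_\theta(x,y)\dd y\dd x.
\]
The function $I$ is analytic and $I(0)=\pi^2/12$. By M\"obius inversion,
\[
    \sum_{v\in\Sigma_Y}P_\theta(v)
    =Y^{2-2s}\left(\frac6{\pi^2}I(\theta)+O(Y^{-1/2})\right).
\]
Let $c_Y(\theta)$ be $A(\theta)$ divided by this sum. We may assume
$\theta_0$ so small that $|I(\theta)|\ge1/2$. Then, by \eqref{Atheta},
\[
    c_Y(\theta)=Y^{2s-2}\bigl(1+O(|\theta|+Y^{-1/2})\bigr)=O(1).
\]
On the coprime pairs in $\cC_Y$, consider
$e^{i\theta L}-c_Y(\theta)e^{i\theta J}$. Since $J=0$ on $\Sigma_Y$, this
is a bounded multiple of a balanced function. Setting $J=0$ outside
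$\cC_Y$, we deduce from \eqref{main} and \eqref{small} that
\begin{equation}\label{near}
    \chi(\theta)=c_Y(\theta)\,\EE e^{i\theta J(X)}
    +O\bigl(\Delta(Y/N)^\delta\bigr).
\end{equation}

\paragraph{Proof of \eqref{llt} and \eqref{modb}.} We may assume $N$
large. Take $Y$ as in \eqref{Y}. Then
$\EE e^{i\theta J(X)}=1+O(|\theta|\Lambda)$, so \eqref{near} and
\eqref{stheta} give, for $|\theta|\le\theta_0$,
\[
    \chi(\theta)=e^{(i\mu\theta-\sigma^2\theta^2/2)\log Y}
    +O\bigl((|\theta|\Lambda+|\theta|^3\log N)N^{-c\theta^2}
    +\log^{-2}N\bigr).
\]
For $\theta_0<|\theta|\le\pi$ we have $\chi(\theta)\ll\log^{-2}N$ by
\eqref{far}. Fourier inversion now yields \eqref{llt} with $\log Y$ in
place of $\log N$ in the main term. The derivative of that term with
respect to $\log Y$ is $O(1/\log N)$, and $\log(N/Y)=O(\Lambda)$. This
proves \eqref{llt}.

Taking instead $Y=\lfloor\sqrt N\rfloor$ in \eqref{near}, and using
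\eqref{far}, we obtain
\begin{equation}\label{decay}
    \chi(\theta)\ll\Delta N^{-c\theta^2}\qquad(|\theta|\le\pi).
\end{equation}
Applied at the multiples of $2\pi/b$, this gives \eqref{modb} and
completes the proof of Theorem~\ref{T1}. Corollary~\ref{C1} follows from
Chebyshev's lower bound for the number of primes. \qed

\section{Conclusions and additional remarks}

Theorem~\ref{T2} transfers any limit law for uniform inputs in which the
first $O(\Lambda)$ divisions are negligible. Consider, for example, a
total cost $\sum_jc(a_j)$, where $0\le c(a)=O(\log2a)$ and $c$ is not
identically zero. Since $a_1\cdots a_J\le N/Y$, the divisions before
$\Sigma_Y$ cost $O(\Lambda)$. Our coupling and \cite[Theorem~3]{BV}
therefore give \eqref{clt} for this cost, with the same mean and
variance constants as for uniform inputs and an error constant depending
on $c$. This covers the number of occurrences of a given quotient and
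the total binary length of the quotients.

Splitting the coefficients into nonnegative parts, we can restate
\eqref{decay} as the bilinear estimate
\[
    \sum_{m,n\le N}\alpha(m)\beta(n)e^{i\theta L(m,n)}
    \ll N^{2-c\theta^2}\qquad(|\alpha|,|\beta|\le1,\ |\theta|\le\pi).
\]
For coprime $m>n$, the parity of $L(m,n)$ is determined by whether the
inverse of $n$ modulo $m$ is less than $m/2$. The case $\theta=\pi$ is
thus closely related to the bound of Duke, Friedlander and Iwaniec
\cite{DFI} for bilinear forms with Kloosterman fractions, which has a
much better exponent. We know of no such description of $L$ modulo $3$.

We have not tried to optimize $\delta$, and for bounded $\Delta$ the
factor $\log\log N$ in our error terms can probably be removed. A more
serious limitation is that Proposition~\ref{P1} uses the averaging over
both inputs. A fixed denominator corresponds to $\Delta\ge N$, so our
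results neither contain nor follow from those of \cite{KL}. Do
\eqref{llt} and the equidistribution of $L$ in residue classes have
analogues for every large fixed denominator?

\begin{thebibliography}{99}

\bibitem{BV} V. Baladi and B. Vall\'ee, Euclidean algorithms are
Gaussian, \emph{J. Number Theory} \textbf{110} (2005), 331--386.

\bibitem{BG} J. Bourgain and A. Gamburd, Expansion and random walks in
$\SL_d(\ZZ/p^n\ZZ)$: I, \emph{J. Eur. Math. Soc.} \textbf{10} (2008),
987--1011.

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, Generalization of
Selberg's $3/16$ theorem and affine sieve, \emph{Acta Math.}
\textbf{207} (2011), 255--290.

\bibitem{BK} J. Bourgain and A. Kontorovich, On Zaremba's conjecture,
\emph{Ann. of Math.} \textbf{180} (2014), 137--196.

\bibitem{DKMS} O. David, T. Kim, R. Mor and U. Shapira, On the rate of
convergence of continued fraction statistics of random rationals,
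arXiv:2401.15586.

\bibitem{Dix} J. D. Dixon, The number of steps in the Euclidean
algorithm, \emph{J. Number Theory} \textbf{2} (1970), 414--422.

\bibitem{Dol} D. Dolgopyat, On decay of correlations in Anosov flows,
\emph{Ann. of Math.} \textbf{147} (1998), 357--390.

\bibitem{DMR} M. Drmota, C. Mauduit and J. Rivat, Primes with an average
sum of digits, \emph{Compos. Math.} \textbf{145} (2009), 271--292.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Bilinear forms with
Kloosterman fractions, \emph{Invent. Math.} \textbf{128} (1997), 23--43.

\bibitem{Gow} W. T. Gowers, A new proof of Szemer\'edi's theorem for
arithmetic progressions of length four, \emph{Geom. Funct. Anal.}
\textbf{8} (1998), 529--551.

\bibitem{Hei} H. Heilbronn, On the average length of a class of finite
continued fractions, in \emph{Number Theory and Analysis}, Plenum, New
York, 1969, 87--96.

\bibitem{Henn} H. Hennion, Sur un th\'eor\`eme spectral et son
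application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.}
\textbf{118} (1993), 627--634.

\bibitem{Hen} D. Hensley, The number of steps in the Euclidean
algorithm, \emph{J. Number Theory} \textbf{49} (1994), 142--182.

\bibitem{HJ} H.-K. Hwang and S. Janson, Delange's Tauberian theorem and
asymptotic normality of random ordered factorizations of integers,
preprint, 2009; published as: A central limit theorem for random ordered
factorizations of integers, \emph{Electron. J. Probab.} \textbf{16}
(2011), 347--361.

\bibitem{KL} T. Kim and J. Lee, Fixed denominator central limit
theorems, arXiv:2612.32020.

\bibitem{LS} J. Lee and H.-S. Sun, Dynamics of continued fractions and
distribution of modular symbols, arXiv:1902.06277.

\bibitem{MOW} M. Magee, H. Oh and D. Winter, Uniform congruence counting
for Schottky semigroups in $\SL_2(\ZZ)$, \emph{J. Reine Angew. Math.}
\textbf{753} (2019), 89--135.

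\bibitem{Mor} I. D. Morris, A short proof that the number of division
steps in the Euclidean algorithm is normally distributed,
arXiv:1502.07616.

\bibitem{NS} A. Nevo and P. Sarnak, Prime and almost prime integral
points on principal homogeneous spaces, \emph{Acta Math.} \textbf{205}
(2010), 361--402.

\bibitem{Pel} S. Peluse, On the polynomial Szemer\'edi theorem in finite
fields, \emph{Duke Math. J.} \textbf{168} (2019), 749--774.

\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the
nonlinear Roth theorem, \emph{Invent. Math.} \textbf{238} (2024),
865--903.

\bibitem{Val} B. Vall\'ee, Dynamical analysis of a class of Euclidean
algorithms, \emph{Theoret. Comput. Sci.} \textbf{297} (2003), 447--486.

\end{thebibliography}

\end{document}
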